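\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title{Finite-time blow-up of entropy solutions for an elastic bar and for a smooth system of two conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent ABSTRACT. -- We show that entropy solutions of a uniformly hyperbolic $2\times2$ system with a uniformly convex entropy can become unbounded in finite time, starting from $BV$ data. The first example is one-dimensional elastodynamics with a softening, piecewise linear stress. The strain stays bounded and the velocity blows up logarithmically. The second example has a $C^\infty$ flux whose Jacobian is everywhere close to $\operatorname{diag}(1,-1)$. There the blow-up occurs for data of arbitrarily small amplitude. All solutions are exact, and their jumps satisfy Liu's condition.

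\tableofcontents

\section{Introduction}

We study the Cauchy problem for two conservation laws,
\begin{equation}\label{sys}
\partial_tU+\partial_xF(U)=0,\qquad U(x,0)=U_0(x),\qquad U=(u,v)\in\R^2 .
\end{equation}
The model case is an elastic bar with strain $u$, velocity $v$ and stress $\sigma(u)$:
\begin{equation}\label{bar}
\partial_tu-\partial_xv=0,\qquad \partial_tv-\partial_x\sigma(u)=0 .
\end{equation}

Solutions of \eqref{sys} are known to stay bounded in three classical situations: the total variation of the data is small \cite{G,BB}; their amplitude is small and both fields are genuinely nonlinear \cite{GL,BCM}; or there are bounded invariant regions \cite{CCS}. For \eqref{bar}, such regions exist when the material hardens, that is, $u\sigma''(u)\ge0$. They supply the bound needed in DiPerna's existence theorem \cite{DP}. Without them the existence theory has been developed in $L^p$ \cite{Lin,Sh}, and it does not decide whether solutions are bounded.

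For three equations, blow-up in $L^\infty$ was established by Jenssen \cite{J}; see also \cite{BJ,Y,JY}. His system has no strictly convex entropy, a point stressed in the survey \cite{B}. The unbounded solutions that we know for two equations have other causes. Singular shocks \cite{KK,HL} appear when the ranges of the two characteristic speeds overlap. The $2\times2$ examples of \cite{Y,BGJ} are boundary value problems. The instantaneous blow-up found by Bourdarias, Choudhury, Guelmame and Junca \cite{BCGJ} for a triangular system requires data outside $BV^{1/3}$, and $BV$ data give bounded solutions there. For the $p$-system, Bressan, Chen and Zhang \cite{BCZ} obtain blow-up of the total variation for approximate solutions whose fronts have inexact speeds.

This leaves the following question. \emph{If a $2\times2$ system is uniformly hyperbolic and has a uniformly convex entropy, do its entropy solutions with $BV$ data remain bounded?} We show that they need not, first for \eqref{bar} and then for a smooth, nearly linear system.

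The assumptions and the notion of solution are fixed in Sections \ref{s:hyp} and \ref{s:def}, and the two theorems are stated in Section \ref{s:main}. Section \ref{s:waves} describes the waves of the bar. Section \ref{s:cycle} builds one cycle of interactions, which is iterated in Section \ref{s:blow}. The smooth system is treated in Section \ref{s:smooth}. The entropy inequalities are checked in Appendix \ref{app}.

\subsection{Uniformly hyperbolic systems}\label{s:hyp}

Both systems in this paper have the following properties on the whole of $\R^2$, for some $c>0$.
\begin{enumerate}
\item[(H1)] $F$ is Lipschitz, and the eigenvalues of $DF$ satisfy $\lambda_1\le-c$ and $\lambda_2\ge c$.
\item[(H2)] There is an entropy pair $(\eta,\psi)$, $D\psi=D\eta\,DF$, with $cI\le D^2\eta\le c^{-1}I$.
\end{enumerate}
For \eqref{bar} they hold whenever $\sigma'$ lies between two positive constants, with the energy $\eta=v^2/2+\int_0^u\sigma$ and $\psi=-v\sigma(u)$. We use the continuous odd stress defined by
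\begin{equation}\label{stress}
\sigma'(u)=\begin{cases}1,&|u|<1,\\ \eps^2,&1<|u|<20,\\ \eps^6,&|u|>20,\end{cases}
\end{equation}
where $0<\eps<1$ is fixed. It is convex for $u\le1$ and concave for $u\ge-1$, so the material softens.

\subsection{Weak and entropy solutions}\label{s:def}

A jump from a left state $U_-$ to a right state $U_+$ satisfies \emph{Liu's condition} \cite{Liu} if the two states are joined by an arc $U(\tau)$, $0\le\tau\le1$, of the Hugoniot locus such that
\begin{equation}\label{liu}
F(U(\tau))-F(U_-)=\omega(\tau)\,(U(\tau)-U_-),\qquad \omega(\tau)\ge\omega(1).
\end{equation}

\begin{definition}
An entropy solution on $[0,T)$ is a distributional solution $U\in C([0,T);L^1_{loc})$ of \eqref{sys} such that:
\begin{itemize}
\item $U$ is bounded and has bounded variation on $\R\times[0,T']$ for each $T'<T$;
\item Liu's condition holds at $\mathcal H^1$-almost every jump point;
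\item $\partial_t\eta(U)+\partial_x\psi(U)\le0$.
\end{itemize}
\end{definition}

For \eqref{bar}, let a front of speed $\pm\omega$ have strain $u_a$ ahead of it and $u_b$ behind it. Then \eqref{liu} is Wendroff's chord condition \cite{W},
\begin{equation}\label{chord}
\frac{\sigma(y)-\sigma(u_a)}{y-u_a}\le\omega^2\quad\text{for all $y$ between $u_a$ and $u_b$}.
\end{equation}
For the stress \eqref{stress}, it holds if $\sigma$ is affine between $u_a$ and $u_b$. By concavity it also holds if $-1\le u_b<u_a$.

\section{Main results}\label{s:main}

\begin{theorem}[Blow-up for the elastic bar]\label{thA}
Let $\sigma$ be given by \eqref{stress} with $\eps$ small enough. There are $T>0$, $\lambda\in(0,1)$ and data with
\begin{equation}\label{data}
|u_0|\le2/3,\qquad |v_0|\le2,\qquad TV\,u_0+TV\,v_0\le13,
\end{equation}
for which \eqref{bar} has an entropy solution on $[0,T)$ such that $u\in L^\infty(\R\times[0,T))$ and
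\[
\|v(\cdot,t)\|_\infty=\frac{|\log(T-t)|}{|\log\lambda|}+O(1)\qquad\text{as }t\to T .
\]
Moreover, for each $m$ there is an entropy solution with finitely many fronts, with data satisfying \eqref{data}, whose velocity exceeds $m$ before time $T$.
\end{theorem}

Thus the amplitude cannot be bounded in terms of the $BV$ norm of the data, even for piecewise constant solutions. The stress \eqref{stress} has corners. The second theorem shows that smoothness of the flux does not prevent blow-up for pairs of conservation laws.

\begin{theorem}[Blow-up for a smooth flux and small amplitude]\label{thB}
For every $\kappa>0$ there is a flux $F\in C^\infty(\R^2;\R^2)$ with a $C^\infty$ entropy pair $(\eta,\psi)$, satisfying
\[
|DF-\operatorname{diag}(1,-1)|\le\kappa,\qquad |D^2\eta-I|\le\kappa\qquad\text{on }\R^2,
\]
which has the following property. For every $\delta>0$ there are $U_0\in BV(\R)$ with $\|U_0\|_\infty\le\delta$, constants $c,\gamma>0$, and an entropy solution on $[0,1)$ such that
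\[
\|U(\cdot,t)\|_\infty\ge c\,(1-t)^{-\gamma}.
\]
\end{theorem}

The flux does not depend on $\delta$. Hence genuine nonlinearity cannot be dropped from the Glimm--Lax amplitude estimate, even for $BV$ data and in the presence of a convex entropy.

As in \cite{J}, the theorems exhibit particular admissible solutions. We do not prove that these are unique among all entropy solutions. We also leave open whether Theorem \ref{thA} holds for a smooth stress.

Both proofs use the fact that a Riemann invariant changes when its characteristic crosses a shock of the other family. The accumulation of such changes is what causes the blow-up in \cite{BCGJ}, where all the shocks are present at $t=0$. Here the shocks amplify very small waves, and these become the next generation of shocks. This is why the data can have finite variation.

\section{The waves of the bar}\label{s:waves}

Piecewise linear laws are a classical source of exact solutions \cite{D,GR}. In Sections \ref{s:waves}--\ref{s:blow}, limits and the symbols $o(1)$, $\sim$ refer to $\eps\to0$, and $\eps$ is taken small enough. We put
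\[
\nu=\eps^3,\qquad H=19\eps,\qquad k=\frac{1-\eps}{1+\eps},\qquad \Lambda=\frac1{1-k^2}\sim\frac1{4\eps}.
\]

\subsection{Riemann invariants}

States are written as pairs $(r,s)$, where
\[
r+s=\int_0^u\sqrt{\sigma'},\qquad r-s=v .
\]
A state is \emph{stiff} if $|r+s|\le1$, that is, $|u|\le1$. It is \emph{soft} if $1\le r+s\le1+H$, that is, $1\le u\le20$. On each of the three ranges $|u|\le1$, $1\le u\le20$ and $u\ge20$, the system is linear:
\begin{equation}\label{lin}
\partial_tr-c\,\partial_xr=0,\qquad \partial_ts+c\,\partial_xs=0,
\end{equation}
with $c=1$, $\eps$ and $\nu$ respectively. Its jumps are admissible contact discontinuities.

Solutions and their admissibility are preserved by translations and dilations of $(x,t)$, by adding a constant to $v$, and by the reflections $(x,u,v)\mapsto(-x,-u,v)$ and $(x,r,s)\mapsto(-x,s,r)$. We use the coordinates
\[
\alpha=t-x,\qquad\beta=t+x .
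\]

\subsection{Shocks from a soft state to a stiff state}

\begin{lemma}\label{shock}
Let $(r_a,s_a)$ be soft, and set $e=r_a+s_a-1$. Let $\Delta>e$, and define $b\in(0,\Delta-e]$ and $\theta\in[0,1)$ by
\begin{equation}\label{mob}
\frac1b=\frac1\Delta+\Lambda\Big(\frac1{\Delta-e}-\frac1\Delta\Big),\qquad \theta=1-\frac b\Delta .
\end{equation}
Assume $b\le2$, and let $(r_b,s_b)$ be the stiff state with $s_b=s_a-\Delta$ and $r_b+s_b=1-b$. Then $(r_b,s_b)$ on the left and $(r_a,s_a)$ on the right form an admissible jump of speed
\[
\omega=\frac{1-k\theta}{1+k\theta}.
\]
Along this jump, $d\alpha=k\theta\,d\beta$.
\end{lemma}

\begin{proof}
Solving \eqref{mob} gives $b=\Delta(1-\theta)$ and $e=D(1-k^2)\theta$, where $D=\Delta/(1-k^2\theta)$. Since $(1-k^2)/\eps=(1+k)^2$ and $\eps(1-k^2)=(1-k)^2$, we find
\begin{align*}
u_a-u_b&=b+e/\eps=D(1+k\theta)^2,\\
v_b-v_a&=2\Delta-b-e=D(1-k^2\theta^2),\\
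\sigma(u_a)-\sigma(u_b)&=b+\eps e=D(1-k\theta)^2 .
\end{align*}
Each line is $\omega$ times the previous one. These are the Rankine--Hugoniot relations. Finally $-1\le u_b<u_a$, so \eqref{chord} holds.
\end{proof}

The large factor $\Lambda$ in \eqref{mob} is the source of amplification: a change of order $\eps$ ahead of the shock produces a change of order one behind it.

\section{One cycle of interactions}\label{s:cycle}

We work in $x>0$ with the condition $u=0$, or $s=-r$, at $x=0$. The cycle runs as follows. An incoming pulse meets its own reflection and opens a thin softened layer. The closing of this layer sends a short tensile pulse outwards. That pulse softens a staircase of small steps which follows the incoming pulse. A last shock amplifies the first three steps into a shorter copy of the incoming pulse, and the remaining steps into a copy of the staircase. In the copy, $r$ is higher by $1/2$.

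\subsection{The states}

\subsubsection*{The height of the pulse}
Put
\[
z=\frac{1+38\eps}{19(1-\eps^2)^2-2\eps},\qquad C=1+H+\eps z,\qquad u_*=20+\frac z{\eps^2}.
\]
The state $(C,0)$ has strain $u_*$ and velocity $C$. The state $(\frac12,\frac12)$ has strain $1$ and velocity $0$. The number $z$ is chosen so that
\[
(u_*-1)(\sigma(u_*)-1)=(19+z/\eps^2)(19\eps^2+\eps^4z)=C^2 .
\]
Therefore
\begin{equation}\label{sstar}
(C,0)\ \big|\ (\tfrac12,\tfrac12)\quad\text{is an admissible jump of speed }-\omega_*,
\end{equation}
where $\omega_*=C/(u_*-1)\sim19\eps^2$. Here and below the left state is written first. Note that $C\to1$ and $\nu\ll\omega_*\ll\eps$.

\subsubsection*{The staircase}
Let $w(r)=1/(2-r)$ and $W=w(C+\frac12)$, so that $W\to2$. Set $E_0=\frac12$, and define the levels $E_j$ through $w_j=w(E_j)$ by
\begin{equation}\label{rec}
\begin{gathered}
w_2=w_0+\frac{W-w_0}\Lambda,\qquad w_1=w_2-\frac{W-1}{\Lambda-1},\\
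w_j=w_2+\frac{w(E_{j-3}+\frac12)-w_2}\Lambda\quad(j\ge3).
\end{gathered}
\end{equation}

\begin{lemma}
The sequence $E_j$ increases strictly to a limit $E_\infty\le\frac12+H$.
\end{lemma}

\begin{proof}
We have $w_0=2/3$, and $\Lambda(w_j-w_0)$ tends to $1/3$, $4/3$, $5/3$ for $j=1,2,3$. Hence $E_0<E_1<E_2<E_3$. If $E_{j-3}\le\frac12+H$, then \eqref{rec} gives $w_j\le w_0+(5/3+o(1))/\Lambda$, uniformly in $j$. Since $w'(\frac12)=4/9$, this means $E_j\le\frac12+(15+o(1))\eps<\frac12+H$. The bound follows by induction. So does monotonicity, because $E_{j-3}<E_{j-2}$ implies $E_j<E_{j+1}$.
\end{proof}

For $0\le i\le j\le\infty$, define $R_{ij}$ and $\theta_{ij}$ by
\[
w(R_{ij})=w_i+\Lambda(w_j-w_i),\qquad \theta_{ij}=1-\frac{2-R_{ij}}{2-E_i}.
\]
Lemma \ref{shock}, with $e=E_j-E_i$ and $\Delta=2-E_i$, shows that
\begin{equation}\label{sij}
(R_{ij},-1)\ \big|\ (E_j,1-E_i)\quad\text{is an admissible jump along }d\alpha=k\theta_{ij}\,d\beta .
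\end{equation}
The level $R_{ij}$ decreases with $i$, down to $R_{jj}=E_j$. From \eqref{rec} we get
\begin{equation}\label{copy}
\begin{gathered}
R_{00}=\tfrac12,\qquad R_{01}=B+\tfrac12,\qquad R_{02}=R_{13}=C+\tfrac12,\\
R_{2j}=E_{j-3}+\tfrac12\quad(3\le j\le\infty),
\end{gathered}
\end{equation}
where $B$ is given by $w(B+\frac12)=1-(W-1)/(\Lambda-1)$. Thus $B<\frac12$ and $B\to\frac12$. We also have $\theta_{00}=0$, $\theta_{02}\to\frac23$, $\theta_{13}\to\frac23$, and $\theta_{ij}\le\frac12$ for $i\ge2$.

\subsubsection*{Two more shocks}
Apply Lemma \ref{shock} with $e=H$ and $\Delta=B$. Apply its mirror image with $e=H$ and $\Delta=C-\frac12$. This gives the admissible jumps
\begin{align}
(G,-B)\ \big|\ (1+H,0)&\quad\text{of speed }\omega_L,& G&=1+B-b_L,\label{sL}\\
(C,-\eps z)\ \big|\ (\tfrac12,S)&\quad\text{of speed }-\omega_M,& S&=\tfrac12-b_M .\label{sM}
\end{align}
Since $\Lambda H\to19/4$, we have $b_L,b_M\to1/21$ and $\omega_L,\omega_M\to1/20$. In particular,
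\begin{equation}\label{GS}
1<G<1+B<\tfrac32,\qquad 0<S<\tfrac12-H .
\end{equation}

\subsection{The fronts}

\subsubsection*{The first layer}
Let $O$ be the point $x=t=\frac12$, that is, $(\alpha,\beta)=(0,1)$. On the rays issued from $O$ with speeds $-\eps,-\nu,\nu,\eps$, take the points $L,Q,N,M$ reached after the respective times
\[
\tau_L=\frac{\omega_L+\nu}{\omega_L+\eps}\,\tau_Q,\quad
\tau_Q=\frac1{1+\nu},\quad
\tau_N=\frac{\omega_*-\nu}{\omega_*+\nu}\,\tau_Q,\quad
\tau_M=\frac{\omega_M+\nu}{\omega_M+\eps}\,\tau_N .
\]
Then the segments $LQ$, $MN$, $NQ$ have speeds $\omega_L$, $-\omega_M$, $-\omega_*$. The four points tend to $(\alpha,\beta)=(1,2)$. Both coordinates increase with time along these segments, so
\[
\alpha_L<\alpha_Q=1,\qquad \alpha_M<\alpha_N<1,\qquad \beta_L<\beta_Q,\qquad \beta_M<\beta_N<\beta_Q .
\]

\subsubsection*{The amplifying shock}
The functions
\[
X=\beta-\frac{\alpha-\alpha_N}k,\qquad Y=\beta-k(\alpha-\alpha_N)
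\]
are constant along lines of speed $\eps$ and $-\eps$ respectively. They equal $\beta$ on $\alpha=\alpha_N$, and $X<Y$ for $\alpha>\alpha_N$. Since $\omega_*<\eps$, the function $Y$ increases from $N$ to $Q$, and so $Y_Q>\beta_N$. Put
\[
\beta_0=\beta_M,\qquad d'=(1-\alpha_L)\frac{1-k^2\theta_{01}}{1-\theta_{13}},\qquad d=\beta_0-1-d',
\]
\[
\lambda=\frac{Y_Q-X_Q}{(1-\alpha_L)(1-\theta_{01})+d\,(1-\theta_{02})},\qquad T=\frac{\beta_Q}{1-\lambda}.
\]
These numbers are positive, and $d'\to0$, $d\to1$, $\lambda\to0$, $T\to2$.

A \emph{piece of type $(i,j)$} is a segment on which $d\alpha=k\theta_{ij}\,d\beta$. Along it,
\begin{equation}\label{XY}
dX=(1-\theta_{ij})\,d\beta,\qquad dY=(1-k^2\theta_{ij})\,d\beta .
\end{equation}
Starting from $Q$, we draw the following pieces one after another.
\[
\begin{array}{c|ccccc}
\text{type}&(0,0)&(0,1)&(0,2)&(1,3)&(2,j),\ j=3,4,\dots\\\hline
\text{increment of }\beta&\lambda\alpha_L&\lambda(1-\alpha_L)&\lambda d&\lambda d'&\lambda(\beta_{j-2}-\beta_{j-3})
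\end{array}
\]
For $j\ge1$, the number $\beta_j$ is defined as the value of $Y$ at the point where the second index becomes $j$. Each increment involves only numbers that are already defined. The sequence $\beta_j$ increases, and $\beta_1>Y_Q>\beta_N>\beta_0$.

\begin{lemma}\label{geo}
We have $X=\beta_1$ where the first index becomes $1$, and $X=\beta_2$ where it becomes $2$. The sequence $\beta_j$ has a finite limit $\beta_\infty$, and
\[
\beta_\infty-\beta_0\to0,\qquad (\beta_3-\beta_2)/\lambda\to1/3 .
\]
Moreover, $X<\beta_3$ on the closure of the union of the pieces.
\end{lemma}

\begin{proof}
At the end of the first piece, $X=\beta_1-(Y_Q-X_Q)$. By \eqref{XY} and the choice of $\lambda$, the next two pieces increase $X$ by $Y_Q-X_Q$. The fourth increases it by
\[
\lambda d'(1-\theta_{13})=\lambda(1-\alpha_L)(1-k^2\theta_{01})=\beta_2-\beta_1 .
\]
Next, $\beta_4-\beta_0\to0$, and $\beta_{j+1}-\beta_j\le\lambda(\beta_{j-2}-\beta_{j-3})$ for $j\ge4$. Summing gives the assertions on $\beta_\infty$. Also $\beta_3-\beta_2=\lambda d(1-k^2\theta_{02})\sim\lambda/3$. Finally, the pieces $(2,j)$ together increase $X$ by at most $\lambda(\beta_\infty-\beta_0)=o(\lambda)$.
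\end{proof}

For $3\le J\le\infty$ we define a Lipschitz curve $\Sigma_J$. It consists of the first four pieces, then the pieces $(2,j)$ with $3\le j<J$, and then pieces of type $(i,J)$ for $2\le i<J$, each continued until $X=\beta_{i+1}$. It ends at a point $Z$ where $X=\beta_J$. In particular $\beta_Z\ge\beta_J$. Since $dX\ge d\beta/2$ when $i\ge2$, we have $(\alpha_Z,\beta_Z)\to(1,2)$ uniformly in $J$. We may therefore assume that
\begin{equation}\label{order}
\alpha_Z<\beta_L,\qquad \alpha_Z+\beta_Z<2T,\qquad \max(\beta_\infty,\ \beta_Z,\ 2T-\beta_L)<9/4 .
\end{equation}

For $0\le J\le\infty$, define the staircase
\[
\rho_J(y)=E_0+\sum_{1\le j<J+1}(E_j-E_{j-1})\,\mathbf 1_{y>\beta_j}.
\]
By Lemma \ref{geo} and the construction of $\Sigma_J$,
\begin{equation}\label{ahead}
\rho_J(X)=E_i,\quad\rho_J(Y)=E_j\qquad\text{inside the piece $(i,j)$ of }\Sigma_J .
\end{equation}

\subsection{The incoming profile is reproduced}

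Let $\mathcal P_J$ be the set of functions $R$ on $(0,\infty)$ such that
\[
R=0\text{ on }(0,\alpha_L),\quad R=B\text{ on }(\alpha_L,1),\quad R=C\text{ on }(1,\beta_0),\quad R=\rho_J\text{ on }(\beta_0,\tfrac94),
\]
and $R$ is nonincreasing on $(\frac94,\infty)$ with values in $[0,E_J]$. Such a function satisfies $0\le R\le C$ and $TV\,R\le3$.

For $J\ge3$ and $\beta>\beta_Q$, let $r_{out}(\beta)$ equal $R_{ij}$ on the range of $\beta$ covered by the piece $(i,j)$ of $\Sigma_J$, and equal $E_J$ for $\beta>\beta_Z$. With the convention $\infty-3=\infty$, set
\[
R^{J-3}(\beta)=r_{out}(\beta_Q+\lambda\beta)-\tfrac12 .
\]

\begin{lemma}\label{prof}
$R^{J-3}$ belongs to $\mathcal P_{J-3}$. It has finitely many jumps if $J$ is finite.
\end{lemma}

\begin{proof}
By \eqref{copy} and the table, $R^{J-3}$ has the required values on $(0,\beta_0)$. It then equals $\rho_{J-3}$ up to the point corresponding to the end of the piece $(2,J)$. Since $dX\le d\beta$, that point is at least $\beta_0+(\beta_3-\beta_2)/\lambda$, which tends to $7/3>9/4$. The later values $R_{iJ}-\frac12$ decrease to $E_J-\frac12\ge0$. For finite $J$ there are finitely many pieces.
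\end{proof}

\begin{proposition}[One cycle]\label{cycle}
Let $3\le J\le\infty$ and $R\in\mathcal P_J$. On
\[
\mathcal D=\{x>0,\ t<T,\ 0<\alpha<\beta_Q\}
\]
there is a $BV$ solution of \eqref{bar} with admissible jumps, with $|u|\le u_*$ and $|v|\le4$, whose traces are as follows.
\begin{enumerate}
\item On $\alpha=0$ the state is stiff and $r=R(\beta)$.
\item On $\alpha=\beta_Q$ the state is stiff and $r=\frac12+R^{J-3}((\beta-\beta_Q)/\lambda)$.
\item On $x=0$ we have $u=0$ and $v\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma$ be the curve formed by $OL$, $LQ$, $\Sigma_J$ and the half-line $\{\alpha=\alpha_Z,\ \beta>\beta_Z\}$. Define
\[
\bar r=\begin{cases}R&\text{on }(0,1)\cup(\beta_Z,\infty),\\ 1&\text{on }(1,\beta_L),\\ G&\text{on }(\beta_L,\beta_Q),\\ r_{out}&\text{on }(\beta_Q,\beta_Z).\end{cases}
\]
Since $R=E_J$ on $(\beta_Z,\frac94)$, we have $\bar r=r_{out}$ on all of $(\beta_Q,\frac94)$. Partition $\mathcal D$ and define the solution by the following table.
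\[
\begin{array}{c|l|l}
&\text{region}&(r,s)\\\hline
\mathrm I&\text{between $x=0$ and $\Gamma$}&(\bar r(\beta),-\bar r(\alpha))\\
\mathrm{II}_1&\text{triangle }OLQ&(1+H,0)\\
\mathrm{II}_2&\text{triangle }OQN&(C,0)\\
\mathrm{II}_3&\text{triangle }ONM&(C,-\eps z)\\
\mathrm{III}_1&0<\alpha<\alpha_M,\text{ right of }OM&(R(\beta),1-C)\\
\mathrm{III}_2&\alpha_M<\alpha<\alpha_N,\text{ right of }MN&(R(\beta),S)\\
\mathrm{IV}&\text{bounded by }NQ,\ \Sigma_J,\ \beta=\beta_Z,\ \alpha=\alpha_N&(\rho_J(Y),1-\rho_J(X))\\
\mathrm V&\alpha_N<\alpha<\alpha_Z,\ \beta>\beta_Z&(R(\beta),1-E_J)
\end{array}
\]

\emph{Inside the regions.} In IV we have $0\le\rho_J(Y)-\rho_J(X)\le H$. The state is therefore soft, and it solves \eqref{lin} with $c=\eps$. The formulas in I, III and V solve \eqref{lin} with $c=1$, so we must check that these states are stiff. In $\mathrm{III}_1$ this follows from $0\le R\le C$. In $\mathrm{III}_2$ we have $\beta>\beta_0$, so $0\le R\le\frac12+H$, and \eqref{GS} applies. In V we have $0\le R\le E_J$. In I there are four cases.
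\begin{itemize}
\item If $\alpha<\alpha_L$, then $\beta<\beta_L$, $s=0$ and $r\in\{0,B,1\}$.
\item If $\alpha_L<\alpha<1$, then $\beta<\beta_Q$, $s=-B$ and $r\in\{B,1,G\}$.
\item If $1<\alpha<\beta_L$, then $s=-1$ and $0\le r\le C+\frac12$.
\item If $\beta_L<\alpha<\beta_Q$, then $s=-G$. The condition $t<T$ and \eqref{order} give $\beta<\frac94$, so $\frac12\le r\le C+\frac12$.
\end{itemize}
In each case $|r+s|\le1$, by \eqref{GS}.

\emph{Across the interfaces.} The segments $OL$, $OQ$, $ON$, $OM$ separate the successive states
\[
(1,0),\quad(1+H,0),\quad(C,0),\quad(C,-\eps z),\quad(C,1-C).
\]
These jumps are contact discontinuities of \eqref{lin}, with the correct speeds $-\eps,-\nu,\nu,\eps$.

The segment $LQ$ carries the jump \eqref{sL}. The segment $MN$ carries \eqref{sM}, because $R=\frac12$ on $(\beta_0,\beta_1)$. The segment $NQ$ carries \eqref{sstar}, because $X\le Y<\beta_1$ there. Along $\Sigma_J$ we have $1\le\alpha<\beta_L$, so $s=-1$ on its left. By \eqref{ahead}, each of its pieces carries the jump \eqref{sij}.

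The solution is continuous across $\beta=\beta_Z$ between IV and V, since $Y\ge X\ge\beta_J$ there. The remaining interfaces lie on $\alpha=\alpha_M$, $\alpha_N$ and $\alpha_Z$. On each of them, both traces are stiff and have $r=R(\beta)$. For the trace from IV on $\alpha=\alpha_N$, this holds because $X=Y=\beta\in(\beta_0,\frac94)$. These interfaces are thus contact discontinuities of speed $1$.

The bounds and the three traces can be read from the table. For the second trace we use again that $\beta<\frac94$ there. The variation is finite because there are finitely many regions, and in each of them $r$ and $s$ are $BV$ functions of one linear coordinate.
\end{proof}

\section{Blow-up of the velocity}\label{s:blow}

We now prove Theorem \ref{thA}. By Lemma \ref{prof}, $R^\infty\in\mathcal P_\infty$. Let $(r,s)$ be given by Proposition \ref{cycle} with $J=\infty$ and $R=R^\infty$. Put $t_n=T(1-\lambda^n)$. The similarity
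\[
(x,t)\mapsto(\lambda^nx,\ t_n+\lambda^nt)
\]
maps $\mathcal D$ onto $\mathcal D_n=\{x>0,\ t<T,\ t_n<\alpha<t_{n+1}\}$. On $\mathcal D_n$, $n\ge0$, we use the image of $(r+\frac n2,\,s-\frac n2)$. It has the same strain, and its velocity is larger by $n$. On $\{0\le t<T,\ x>t\}$ we use the stiff solution $(R^\infty(\beta),-\frac12)$.

By properties 1 and 2 of the proposition, on each line $\alpha=t_n$ both traces are stiff and $r$ is continuous. These lines are therefore contact discontinuities. By property 3, extending $u$ as an odd function of $x$ and $v$ as an even one creates no jump at $x=0$. A strip $t\le T'<T$ meets only finitely many $\mathcal D_n$. Together with Appendix \ref{app}, this shows that we have an entropy solution on $[0,T)$.

Its data are $u_0=R^\infty-\frac12$ and $v_0=R^\infty+\frac12$ for $x>0$, and they satisfy \eqref{data}. We have $|u|\le u_*$ everywhere, and
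\[
n\le\|v(\cdot,t)\|_\infty\le n+4\qquad\text{for }t_n\le t<t_{n+1},
\]
where the lower bound is attained next to $x=0$. This is the announced rate.

For the last assertion, start from $R^{3n}$ and glue $n$ cycles in the same way, with $J=3n,3n-3,\dots,3$. The resulting solution on $[0,t_n)$ has finitely many fronts. Its data satisfy \eqref{data}, and its velocity reaches $n-1$. \qed

\section{Blow-up for a smooth flux}\label{s:smooth}

This section proves Theorem \ref{thB}, and its notation is independent of Sections \ref{s:waves}--\ref{s:blow}. The flux will equal $F^0(U)=(u,-v)$ outside a sequence of rectangles. In the central part of each rectangle the system is triangular, and the two unknowns exchange roles from one rectangle to the next.

\subsection{A triangular amplifier}

Fix $g,\chi\in C_c^\infty(-1,1)$, with $g$ odd and nonzero, $\chi$ even, $\chi\ge0$, and $\chi=1$ on the support of $g$. For small $\mu>0$, consider
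\begin{equation}\label{tri}
\partial_ty+\partial_xf(y)=0,\qquad\partial_tz+\partial_x(a(y)z)=0,
\end{equation}
where $f(y)=y+\mu g(y)$ and $a(y)=-1-\mu\chi(y)$. We assume $\mu\|g'\|_\infty\le\frac14$.

As in \cite{BCGJ}, let $A'=a'/(a-f')$, here with $A(-1)=0$. For smooth solutions, the Riemann invariant $ze^{A(y)}$ is transported with speed $a(y)$. Hence $e^Az^2/2$ is an entropy, with flux $ae^Az^2/2$. Since $A'$ is odd, $A$ has compact support in $(-1,1)$.

\begin{lemma}\label{amp}
There is $\Lambda_\mu>1$ with the following property. Let $y$ be the entropy solution of the Riemann problem from $-1$ to $1$, or from $1$ to $-1$. On the half-plane $x+t>0$, extend it to $t<0$ by its right state. Let $z_0\ge0$ belong to $BV(0,\infty)$. Then the second equation of \eqref{tri} has a locally $BV$ solution on this half-plane such that $0\le z\le\Lambda_\mu\sup z_0$ and
\[
z=z_0(x+t)\ \text{ for }x>\tfrac54t,\qquad z=\Lambda_\mu\, z_0(\Lambda_\mu(x+t))\ \text{ for }x<\tfrac34t .
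\]
\end{lemma}

\begin{proof}
Write $y=y(\xi)$ with $\xi=x/t$. The function
\[
\phi(\xi)=\frac1{\xi+1}-\frac1{\xi-a(y(\xi))}
\]
is nonnegative and vanishes outside $[\frac34,\frac54]$. It is the same for both Riemann problems, because $f$ is odd and $a$ is even. For the increasing one, $y(\xi)$ minimizes $(1-\xi)y+\mu g(y)$ on $[-1,1]$. When $\xi$ is near $1$, this forces $g(y(\xi))<0$, and hence $\phi(\xi)>0$. So $\Lambda_\mu=\exp\int\phi$ is larger than $1$.

Put $b=(x+t)\exp\int_{x/t}^\infty\phi$ for $t>0$, and $b=x+t$ for $t\le0$. This Lipschitz function satisfies $b_t+a(y)b_x=0$. For $t>0$,
\[
b_x=\frac{\xi+1}{\xi-a}\,\exp\int_\xi^\infty\phi\ \in(0,\Lambda_\mu],
\]
which is a $BV$ function of $\xi$. Set $z=z_0(b)\,b_x$. If $\Phi'=z_0$, then $z=\partial_x\Phi(b)$ and $az=-\partial_t\Phi(b)$, so $z$ solves the equation. It has the stated values.
\end{proof}

The jumps of $(y,z)$ are of two kinds. Where $y$ is continuous, they are contact discontinuities, for which $\omega$ is constant in \eqref{liu}. Where $y$ jumps, the Hugoniot arc from the left state is
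\begin{equation}\label{hug}
\omega(y)=\frac{f(y)-f(y_-)}{y-y_-},\qquad z(y)=z_-\,\frac{\omega(y)-a(y_-)}{\omega(y)-a(y)} .
\end{equation}
Condition \eqref{liu} is then Oleinik's condition for the scalar law, so it holds. For $0\le z_-\le31$ we have $z(y)\ge0$ and $z'(y)=O(\mu)$.

\subsection{The flux and its entropy}

In the variables $u=y+2$ and $v=z+1$, the system \eqref{tri} has the following flux and entropy pair:
\begin{align*}
F^\mu&=\big(u+\mu g(y),\ -v-\mu\chi(y)z\big),\\
\eta^\mu&=\tfrac12(u^2+v^2)+\tfrac12(e^A-1)z^2,\\
\psi^\mu&=\tfrac12(u^2-v^2)+\mu\Big(ug(y)-\int_{-1}^yg\Big)+\tfrac12(ae^A+1)z^2+(a+1)z .
\end{align*}
All three agree with their values for $\mu=0$ when $u$ lies outside a compact subset of $(1,3)$.

To localize in $v$ while keeping an entropy, we cut off a potential, in the spirit of Godunov's symmetric form \cite{Go}. If $M=\nabla\eta\cdot F-\psi$, the relation $D\psi=D\eta\,DF$ is equivalent to
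\begin{equation}\label{pot}
\nabla M=D^2\eta\;F .
\end{equation}
Thus any $M$ and any $\eta$ with positive definite Hessian determine a flux $F$ and an entropy flux $\psi$.

Let $M^\mu$ be the potential of $(F^\mu,\eta^\mu,\psi^\mu)$, so that $M^0=(u^2-v^2)/2$. Choose $\zeta\in C_c^\infty(\frac45,41)$ equal to $1$ on $[\frac9{10},40]$, and put
\[
\tilde\eta^\mu=\zeta(v)(\eta^\mu-\eta^0),\qquad \tilde M^\mu=\zeta(v)(M^\mu-M^0).
\]
These functions have compact support in $K_0=(1,3)\times(\frac45,41)$, and each of their derivatives is $O(\mu)$.

Let $\Pi(u,v)=(v,u)$ and $K_n=4^n\Pi^nK_0$ for $n\in\mathbb Z$. These open rectangles are pairwise disjoint, because $u>3$ on $K_n$ for every $n\ge1$. Set $\mu_n=\mu$ for $n\ge0$ and $\mu_n=\mu e^{-n^2}$ for $n<0$. Define
\begin{align*}
\eta(U)&=\eta^0(U)+\sum_{n\in\mathbb Z}16^n\,\tilde\eta^{\mu_n}(4^{-n}\Pi^nU),\\
M(U)&=M^0(U)+\sum_{n\in\mathbb Z}(-16)^n\,\tilde M^{\mu_n}(4^{-n}\Pi^nU),
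\end{align*}
and define $F$ by \eqref{pot}.

A derivative of order $m$ of the $n$th term is $O(4^{n(2-m)}\mu_n)$, which is summable as $n\to-\infty$. So $\eta$ and $M$ are smooth on $\R^2$, including at the origin. Rescaling $K_n$ to $K_0$ shows that $D^2\eta-I$ and $DF-DF^0$ are $O(\mu)$, uniformly in $n$. We fix $\mu$ so small that both are at most $\kappa$.

The flux has the following two properties.
\begin{enumerate}
\item[(a)] On $4^n\Pi^n([1,3]\times[1,40])$ the system is \eqref{tri} with parameter $\mu_n$, for the unknown $4^{-n}\Pi^nU=(y+2,z+1)$. When $n$ is odd, $x$ is replaced by $-x$.
\item[(b)] $F=F^0$ on $4^n\Pi^n\mathcal L$ for every $n$, where
\[
\mathcal L=\big(\{1,3\}\times[\tfrac34,32]\big)\cup\big([4,8]\times[\tfrac34,4]\big)\cup\big([1,8]\times\{\tfrac34\}\big).
\]
\end{enumerate}
For (b), note that $\mathcal L$ misses $K_0$. It misses the other even rectangles because $1\le u\le8$ on $\mathcal L$. It misses $K_1=(\frac{16}5,164)\times(4,12)$, and it misses the other odd rectangles because $\frac34\le v\le32$.

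\subsection{The solution}

\subsubsection*{The profiles}
Fix an even integer $m\le0$ with $9\cdot4^m\le\delta$. For $n\ge m$, let $N_n$ be the least odd positive integer such that $\Gamma_n:=\Lambda_{\mu_n}^{N_n}\ge32$. It does not depend on $n$ when $n\ge0$. Put
\[
\tau_{m-1}=1,\qquad\tau_n=2^{-N_n-1}\tau_{n-1},\qquad p_{n,j}=2^{-j}\tau_{n-1}\quad(1\le j\le N_n).
\]
We define functions $P_n$ on $\R$ and $Q_n$ on $(-\infty,\tau_n)$. For $p>p_{n,1}$, let $P_n=1$. As $p$ decreases, $P_n$ switches between $1$ and $3$ at each $p_{n,j}$, so that it equals $3$ on $(\tau_{n+1},p_{n,N_n})$. The remaining values are determined by
\begin{equation}\label{PQ}
\begin{aligned}
P_n(p)&=4Q_{n+1}(p),&&p<\tau_{n+1},\\
Q_n(\tau_n-b)&=1+\Gamma_n^{-1}\big(4P_{n+1}(\tau_n-b/\Gamma_n)-1\big),&&b>0 .
\end{aligned}
\end{equation}
If $1\le P_{n+1}\le8$, then $1\le Q_n\le1+31/\Gamma_n\le2$. Hence \eqref{PQ} defines a map on sequences $(P_n)_{n\ge m}$ with values in $[1,8]$. It is a contraction of ratio $\frac12$ in the supremum norm. The new $P_n$ has variation at most $2N_n+5+\frac12TV\,P_{n+2}$. So there is a fixed point, and it satisfies $TV\,P_n\le4\max_{j\ge m}N_j+10$.

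\subsubsection*{The regions}
Let $p=1-t+x$ and $q=1-t-x$. In $0\le t<1$ define, for $n\ge m$,
\[
\Omega_n=\begin{cases}\{\tau_{n+1}<p<\tau_{n-1},\ q<\tau_n\},&n\text{ even},\\ \{\tau_{n+1}<q<\tau_{n-1},\ p<\tau_n\},&n\text{ odd}.\end{cases}
\]
Together with $\Omega_{m-1}=\{p>1\}\cup\{q>\tau_m\}$, these sets partition the strip up to their boundaries.

On $\Omega_{m-1}$, set $U=4^m(P_m(p),Q_m(q))$, with $Q_m$ extended by $\frac34$ for $q>\tau_m$. The values lie in $4^m\mathcal L$, so by (b) this is a solution whose jumps are contact discontinuities. The line $t=0$ lies in $\Omega_{m-1}$. This defines $U_0\in BV$, with $|U_0|\le9\cdot4^m\le\delta$.

Now let $n\ge m$ be even. For odd $n$, exchange $u$ with $v$ and $p$ with $q$ in everything that follows. On $\Omega_n$ write $U=4^n(y+2,z+1)$. Let $y$ consist of $N_n$ Riemann waves, centred at the points $(p,q)=(p_{n,j},\tau_n)$ and joining the successive values of $P_n-2$. The $j$th wave starts at time $1-(p_{n,j}+\tau_n)/2\ge1-p_{n,j}$, and its speeds lie in $[\frac34,\frac54]$. For $t<1$ it therefore stays in $|p-p_{n,j}|\le p_{n,j}/4$. These bands are disjoint and contained in $\tau_{n+1}<p<\tau_{n-1}$, so the waves do not meet.

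Ahead of the first wave, put $z=Q_n(q)-1$. Continue $z$ through the successive waves by Lemma \ref{amp}. All the centres lie on $q=\tau_n$, so the variable $x+t$ of that lemma is $b=\tau_n-q$ each time. We obtain $0\le z\le31$ on $\Omega_n$. Behind the last wave, \eqref{PQ} gives
\[
z+1=1+\Gamma_n\big(Q_n(\tau_n-\Gamma_nb)-1\big)=4P_{n+1}(q).
\]
By (a), $U$ solves \eqref{sys} on $\Omega_n$. The arcs \eqref{hug} stay in the rectangle of (a) when $\mu$ is small, so the jumps satisfy Liu's condition. The trace of $U$ on $p=\tau_{n+1}$ is
\begin{equation}\label{exit}
4^{n+1}\big(\tfrac34,\ P_{n+1}(q)\big).
\end{equation}

\subsubsection*{The interfaces and the blow-up}
There is no jump between $\Omega_{m-1}$ and $\Omega_m$ on $p=1$. The other interfaces are the half-lines $\{q=\tau_n,\ p<\tau_{n-1}\}$ for even $n\ge m$, and their analogues for odd $n$.

On the side $q>\tau_n$ of such a half-line, the trace is $4^n(P_n(p),\frac34)$. This follows from \eqref{exit} for the index $n-1$, or from the definition if $n=m$. On the other side there are two cases.
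\begin{itemize}
\item If $p>\tau_{n+1}$, the trace comes from $\Omega_n$. It equals $4^n(P_n(p),z+1)$, with $P_n(p)\in\{1,3\}$ and $1\le z+1\le32$.
\item If $p<\tau_{n+1}$, the trace comes from $\Omega_{n+1}$. It equals $4^{n+1}(Q_{n+1}(p),1)=4^n(P_n(p),4)$, with $4\le P_n(p)\le8$.
\end{itemize}
In both cases only $v$ jumps, the interface has speed $-1$, and the segment joining the two states lies in $4^n\mathcal L$. By (b), the jump is an admissible contact discontinuity.

A strip $t\le T'<1$ meets only finitely many $\Omega_n$. With Appendix \ref{app}, we conclude that $U$ is an entropy solution on $[0,1)$.

If $1-t<\tau_n$, almost every point near $x=0$ lies in some $\Omega_j$ with $j\ge n$, and $|U|\ge4^n$ there. Since $\tau_n$ is a geometric sequence for $n\ge0$, this gives $\|U(\cdot,t)\|_\infty\ge c(1-t)^{-\gamma}$ with $\gamma=2/(N_0+1)$. Theorem \ref{thB} is proved. \qed

\appendix
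\section{The entropy inequality}\label{app}

For the bar, the solution solves a linear system inside each region, and there the energy is conserved. An interface of speed $\pm\omega$, $\omega>0$, dissipates energy at the rate
\[
\omega\int_{u_a}^{u_b}\big(\sigma(u_a)+\omega^2(y-u_a)-\sigma(y)\big)\,dy .
\]
This is nonnegative by \eqref{chord}.

For the smooth system, the chain rule in $BV$ shows that $\partial_t\eta(U)+\partial_x\psi(U)$ is concentrated on the jumps. We use Lax's computation \cite{Lax}. Along an arc \eqref{liu}, put
\begin{align*}
E&=\psi(U)-\psi(U_-)-\omega\,(\eta(U)-\eta(U_-)),\\
\rho&=\eta(U_-)-\eta(U)-\nabla\eta(U)\cdot(U_--U).
\end{align*}
Differentiating gives $E'=\omega'\rho$ and $\rho'=U'\cdot D^2\eta(U)(U-U_-)$. Therefore
\[
E(1)=\int_0^1(\omega(1)-\omega(\tau))\,\rho'(\tau)\,d\tau .
\]
This vanishes for contact discontinuities. On the arcs \eqref{hug}, both $U'$ and $U-U_-$ make an angle $O(\mu)$ with the same coordinate half-axis, and $D^2\eta=I+O(\mu)$. So $\rho'\ge0$ for small $\mu$, and Liu's condition gives $E(1)\le0$, as required.

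\end{document}
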